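\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SP}{Sp}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Vect}{Vect}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\diag}{diag}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}\newcommand{\ft}{\mathfrak t}
\newcommand{\BR}{{\bf R}}\newcommand{\BZ}{{\bf Z}}\newcommand{\BQ}{{\bf Q}}
\newcommand{\cV}{\mathcal V}\newcommand{\cE}{\mathcal E}
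\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\bD}{{\bf D}}
\newcommand{\ep}{\varepsilon}

\title[Local superrigidity of lattice actions]{Local superrigidity of lattice actions on closed manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a cocompact lattice in a simple Lie group $G$ with property (T), for example $\SL(n,\BR)$ with $n\geq 3$. The main theorem says that, among the smooth actions of $\Gamma$ on a closed manifold, those that extend to $G$ form an open set. Nothing is assumed about the dimension, invariant measures, or hyperbolicity. We also construct exotic lattice actions showing that the statement fails in every finite class of differentiability.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Extension of lattice actions}

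Throughout, $G$ is a connected, noncompact, simple Lie group with finite center and property (T). Thus $G$ has real rank at least two, or is locally isomorphic to $\SP(n,1)$, $n\geq 2$, or to $F_4^{-20}$. We let $\Gamma<G$ be a cocompact lattice. Superrigidity says that linear representations of $\Gamma$ extend to $G$, up to compact error. We prove a local form of this statement with $\Diff(M)$ as target. Actions of $\Gamma$ are compared on a finite generating set, and actions of $G$ on a compact neighborhood of the identity.

\begin{thm}\label{thm:main}
Let $\rho$ be a $C^\infty$ action of $G$ on a closed manifold $M$. There is $r<\infty$ such that every $C^\infty$ action $\alpha$ of $\Gamma$ on $M$ that is sufficiently $C^r$-close to $\rho|_\Gamma$ extends to a $C^\infty$ action $\sigma$ of $G$.

Given $l<\infty$, one can choose $r$ so that $\sigma\to\rho$ in $C^l$ as $\alpha\to\rho|_\Gamma$ in $C^r$.
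\end{thm}

The theorem applies to the action on the projectivization of any representation, to smooth compactifications of homogeneous spaces, and to actions induced from arbitrary flows through a character of a parabolic subgroup. Such actions may have fixed points, open orbits and continuous families of orbits all at once. Often they are not locally rigid, because $\rho$ itself can be deformed. The theorem says that this is the only way for local rigidity to fail.

\begin{cor}\label{cor:rigid}
Suppose that, for some $l$, every smooth $G$-action sufficiently $C^l$-close to $\rho$ is smoothly conjugate to $\rho$. Then, for some $r$, every smooth $\Gamma$-action sufficiently $C^r$-close to $\rho|_\Gamma$ is smoothly conjugate to $\rho|_\Gamma$.
\end{cor}

\subsection{Relation to the Zimmer Program}

Fisher and Melnick \cite{FM} classified the smooth actions of $\SL(n,\BR)$ on closed $n$-manifolds. They conjectured that a lattice action in this dimension is finite, extends to the Lie group, or is assembled from tori by surgeries generalizing those of Katok--Lewis \cite{KL}. Behind the conjecture is a question that makes sense in every dimension: \emph{which actions of a lattice come from the ambient group?}

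The global results on this question that we know of restrict the dimension or require an invariant measure. Brown--Fisher--Hurtado \cite{BFH} proved finiteness below dimension $n-1$, and Brown--Rodriguez Hertz--Wang \cite{BRHW} classified the actions in dimension $n-1$. In dimension $n$, Brown--Lee \cite{BL} treat actions of positive entropy and Rodriguez Hertz--Wang \cite{RHW} treat real-analytic actions. For measure-preserving actions see Lee--Miller \cite{LM}.

The earlier local results concern particular classes of actions. Isometric actions are treated by Benveniste \cite{Ben} and Fisher--Margulis \cite{FMa1}, and affine actions on homogeneous spaces by Fisher--Margulis \cite{FMa2}. Actions on flag manifolds are treated by Kanai \cite{Kan}, Katok--Spatzier \cite{KS2} and Brown--Rodriguez Hertz--Wang \cite{BRHW}, and in rank one by Yue \cite{Yue}. Several of these results also cover nonuniform lattices, or actions that do not extend to $G$; ours does not. On the other hand, Theorem \ref{thm:main} covers every smooth $G$-action. It shows that the alternative ``extends to $G$'' of the Fisher--Melnick conjecture is stable in every dimension. In particular, near a $G$-action no deformations exist beyond those of the $G$-action, such as the ones in \cite{FM} or \cite{Fdef}.

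\subsection{Exotic actions of finite smoothness}

The integer $r$ in our proof grows with the Lyapunov exponents of $\rho$, and the proof needs more than a fixed number of derivatives of $\alpha$. This reflects an actual phenomenon.

\begin{thm}\label{thm:exotic}
There is a cocompact lattice $\Gamma<\SL(3,\BR)$ with the following property. For every $r<\infty$ there are a real-analytic action $\rho$ of $\SL(3,\BR)$ on ${\bf S}^3\times{\bf S}^2\times{\bf S}^2\times{\bf S}^1$ and a continuous path $\alpha_t$ of $C^r$ actions of $\Gamma$, with $\alpha_0=\rho|_\Gamma$, such that for $t\neq0$ the action $\alpha_t$ extends to no action of $\SL(3,\BR)$ by homeomorphisms.
\end{thm}

\subsection{Method, and other lattices}

The suspension of $\alpha$ is a $G$-action on $(\Gamma\backslash G)\times M$, and we must conjugate it to a product. The linearized equation has coefficients in the vector fields on $M$. This representation is not unitary, and nothing is known about it except that it grows at most exponentially. We therefore differentiate the equation many times along $\Gamma\backslash G$. This twists the coefficients by a finite-dimensional representation whose weights dominate that growth, and the Bochner formula of Matsushima--Murakami \cite{MM} and Raghunathan \cite{Rag} then solves the twisted equation. We integrate back using the vanishing of $H^1(\Gamma,F)$ for finite-dimensional $F$. The resulting estimates are not tame in the usual sense. We compensate by tracking frequencies along $\Gamma\backslash G$ and along $M$ separately in a Newton scheme.

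The growth of the Bochner term with the highest weight is familiar from work on analytic torsion \cite{BV}. The use of a hard implicit function theorem for lattice actions goes back to \cite{Ben} and \cite{Fcoh}, and KAM schemes in higher rank to \cite{DK}. The frequency analysis along contracted directions is in the spirit of \cite{KS1}.

Cocompactness is used throughout, and we leave open:

\begin{qtn}
Does Theorem \ref{thm:main} hold for nonuniform lattices, such as $\SL(n,\BZ)$?
\end{qtn}

\begin{qtn}
Is the set of smooth $\Gamma$-actions on $M$ that extend to $G$ also closed?
\end{qtn}

\section{Suspensions and invariant differential operators}

Let $K<G$ be a maximal compact subgroup and $\fg=\fk\oplus\fp$ the Cartan decomposition, with the inner product given by the Killing form. Let $X_i$ be an orthonormal basis of $\fp$. Put $B=\Gamma\backslash G$ and $X=B\times M$. We regard $Z\in\fg$ as a left-invariant vector field on $G$, hence as a vector field on $B$ and on $X$. The right regular representation on functions on $B$ is denoted $\pi$.

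\subsection{The suspension}

Let $\cV=C^\infty(B,\Vect(M))$ be the space of vertical vector fields on $X$. A bar denotes the mean over $B$, and $\cV_0$ is the subspace of mean zero. The group $K$ acts on $X$ by $(x,m)k=(xk,\rho(k)^{-1}m)$, and we fix $K$-invariant metrics on both factors. We write $|\cdot|_s$ for $C^s$ norms, $\|\cdot\|_s$ for the norms of $H^s(X)$, and $\|\cdot\|$ for the $L^2$ norm. Let $\theta_\rho(Z)\in\Vect(M)$ be the generator of the flow $\rho(\exp(-tZ))$.

\begin{defn}
A linear map $\theta:\fg\to\cV$ is \emph{admissible} if the vector fields $Z+\theta(Z)$ generate a right action of $G$ on $X$, and $\theta=\theta_\rho$ on $\fk$.
\end{defn}

\begin{lemma}\label{lem:susp}
An action $\alpha$ that is $C^{s+1}$-close to $\rho|_\Gamma$ determines an admissible $\theta$ that is $C^s$-close to $\theta_\rho$. Suppose that a diffeomorphism $h(x,m)=(x,h_x(m))$ of $X$ carries each $Z+\theta(Z)$ to $Z+\theta'(Z)$, where $\theta'(Z)$ is independent of $x$. Then $\alpha$ extends to a smooth action of $G$.
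\end{lemma}

\begin{proof}
Embed $M$ equivariantly in an orthogonal representation of $K$, and let $p$ be the nearest-point retraction of a tubular neighborhood. Choose a smooth, compactly supported, right $K$-invariant function $\chi\geq0$ on $G$ with $\sum_\gamma\chi(\gamma g)=1$. Set
\[
\Psi(g)(m)=p\Big(\sum_{\gamma\in\Gamma}\chi(\gamma g)\,\rho(\gamma g)^{-1}\alpha(\gamma)m\Big).
\]
Then $\Psi(\gamma g)\alpha(\gamma)=\Psi(g)$ and $\Psi(gk)=\rho(k)^{-1}\Psi(g)$. For $g$ in a compact fundamental set, $\Psi(g)$ is close to $\rho(g)^{-1}$. Thus $(g,m)\mapsto(\Gamma g,\Psi(g)m)$ identifies the suspension $\Gamma\backslash(G\times M)$ of $\alpha$ with $X$. Right translation in the first factor gives $\theta$.

Given $h$, the conjugated action has the form $(x,m)g=(xg,\sigma'(g)^{-1}m)$ for a smooth action $\sigma'$ of $G$ on $M$. Put $\Psi'(g)=h_{\Gamma g}\Psi(g)$. Then $\Psi'(g)=\sigma'(g)^{-1}\Psi'(1)$, and so $\alpha(\gamma)=\Psi'(1)^{-1}\sigma'(\gamma)\Psi'(1)$.
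\end{proof}

For admissible $\theta$, write $\theta=\bar\theta+e$. Both summands are $K$-equivariant, and $e$ vanishes on $\fk$. Define
\begin{gather*}
D(Z)v=\pi(Z)v+[\bar\theta(Z),v]\qquad(v\in\cV),\\
\Omega(Z,Z')=[\bar\theta(Z),\bar\theta(Z')]-\bar\theta([Z,Z']).
\end{gather*}
The fields $Z+\theta(Z)$ satisfy the bracket relations of $\fg$. Separating the mean from the rest gives, for $Z,Z'\in\fp$,
\begin{equation}\label{eq:flat}
\begin{gathered}
\Omega(Z,Z')=-\overline{[e(Z),e(Z')]},\\
D(Z)e(Z')-D(Z')e(Z)=-[e(Z),e(Z')]-\Omega(Z,Z').
\end{gathered}
\end{equation}
So, up to errors quadratic in $e$, the map $D$ is a representation and $e$ is a cocycle.

\subsection{Representations of large weight}

Let $H\in\fp$ be half the coroot of the highest restricted root. The eigenvalues of $\ad H$ lie in $[-1,1]$, the value $1$ is attained, and $H$ is conjugate to $-H$. The \emph{weight} of an irreducible finite-dimensional $G$-module is the largest eigenvalue of $H$ on it. The weight of a general finite-dimensional module $(W,\tau)$ is the least weight of an irreducible summand. Dual modules have the same weight.

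If $W$ is irreducible, the top eigenspace of $H$ is preserved by a parabolic subgroup. Hence \emph{its $K$-translates span $W$}.

Give $W$ an inner product for which $\tau(\fk)$ is skew and $\tau(\fp)$ is symmetric, and put $\tau_i=\tau(X_i)$. For $\omega=(\omega_i)\in\fp\otimes W$ let
\[
T(\omega)=\Big|\sum_i\tau_i\omega_i\Big|^2+\sum_{i<j}|\tau_i\omega_j-\tau_j\omega_i|^2 .
\]

\begin{lemma}\label{lem:gap}
One has $T(\omega)\geq c(W)|\omega|^2$, where $c(W)\to\infty$ as the weight of $W$ tends to infinity.
\end{lemma}

\begin{proof}
We first show that $\ad Y|_\fp$ has rank greater than two for every nonzero $Y\in\fk$. For $\SP(n,1)$, $n\geq2$, and $F_4^{-20}$, the weights of $\fk$ on $\fp$ are $\pm\epsilon_0\pm\epsilon_i$, $1\le i\le n$, and $\frac12(\pm\epsilon_1\pm\epsilon_2\pm\epsilon_3\pm\epsilon_4)$, respectively. They still span when one opposite pair is removed, which proves the claim.

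In higher rank, suppose that $Y$ rotates a plane $\fp_1$ and kills its complement $\fp_0$. Some $s\in\exp\BR Y$ acts as $-1$ on $\fp_1$. Take $0\neq x\in\fp_1$ and $z\in\fp\setminus\BR x$ commuting with $x$. Applying $s$ shows that both components of $z$ commute with $x$. The plane $\fp_1$ is not abelian, since $\langle[x,[Y,x]],Y\rangle\neq0$. So the component of $z$ in $\fp_0$ is nonzero, and by rotation it commutes with $\fp_1$. Thus $\mathfrak z=\{z\in\fp_0:[z,\fp_1]=0\}$ is nonzero. The $(+1)$-eigenspace of $s$ in $\fk$ preserves $\mathfrak z$. If $y$ is in the $(-1)$-eigenspace and $z\in\mathfrak z$, then $[y,z]$ lies in $\fp_1$ and is orthogonal to $\fp_1$, so it vanishes. Hence $\mathfrak z$ is $K$-invariant, contradicting the irreducibility of $\fp$.

Now complexify, and assume that $W$ is irreducible. Expanding $T$ shows that it is the quadratic form of $1\otimes R+N$, where
\[
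R=\sum_i\tau_i^2,\qquad N=\pm\sum_a\ad Y_a|_\fp\otimes\tau(Y_a),
\]
and $Y_a$ is an orthonormal basis of $\fk$. Let $W_\nu\subset W$ be an irreducible $K$-submodule of highest weight $\nu$, relative to a maximal torus $\ft\subset\fk$. The operator $R$ is the difference of the Casimir operators of $G$ and $K$, so it acts on $W_\nu$ by a scalar $R_\nu$. The constituents of $\fp\otimes W_\nu$ have highest weights $\nu+\beta$, with $\beta$ a weight of $\fp$. The Casimir formula therefore gives $\|N\|\leq\max_\beta|\langle\nu,\beta\rangle|+C$ on $\fp\otimes W_\nu$.

Split $\fp$ orthogonally into a subspace centralized by $\ft$ and $\ft$-invariant planes, with weights $\pm\beta$ and orthonormal bases $X_\beta,X'_\beta$. The bracket $[X_\beta,X'_\beta]$ lies in $\ft$ and is dual to $\pm\beta$. For a unit vector $v$ of weight $\nu$ we get
\[
|\langle\nu,\beta\rangle|=|\langle\tau([X_\beta,X'_\beta])v,v\rangle|\leq|\tau(X_\beta)v|^2+|\tau(X'_\beta)v|^2 .
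\]
Summing over the planes gives $R_\nu\geq\sum_\beta|\langle\nu,\beta\rangle|$. By the first part, this sum has at least two nonzero terms when $\nu\neq0$. By homogeneity and compactness there is $c>0$, depending only on $G$, with
\[
\max_\beta|\langle\nu,\beta\rangle|\leq(1-c)R_\nu,\qquad c|\nu|\leq R_\nu .
\]
So $T\geq cR_\nu-C$ on $\fp\otimes W_\nu$. The Casimir eigenvalue of $W$ is at most $R_\nu+C(1+|\nu|)^2\leq C'(1+R_\nu)^2$, and it tends to infinity with the weight. Hence so does $\min_\nu R_\nu$.
\end{proof}

\subsection{A complex of invariant operators}

Choose $Z_0\neq0$ with $[H,Z_0]=Z_0$. The orbit $\cN=\Ad(G)Z_0$ is a connected analytic manifold spanning $\fg$. Let $W_k$ be the space of restrictions to $\cN$ of homogeneous polynomials of degree $k$. Its dual $W_k^*$ is the span of the powers $Z^k$, $Z\in\cN$, in the enveloping algebra $U=U(\fg)$. This module is generated by $Z_0^k$, so it has weight $k$. Define $G$-equivariant differential operators
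\begin{gather*}
\cE_{k,m}:W_k\otimes C^\infty(B)\to W_{k+m}\otimes C^\infty(B),\\
(\cE_{k,m}\Phi)(Z)=\pi(Z)^m\Phi(Z).
\end{gather*}
Put $\cE_k=\cE_{0,k}$, so that $\cE_{k,m}\cE_k=\cE_{k+m}$.

Let $C_0^\infty(B)$ denote the functions of mean zero. An operator on it has \emph{order} $m$ if it is bounded from $H^{s+m}(B)$ to $H^s(B)$ for every real $s$. The operators of finite order form an algebra $\cS$.

\begin{prop}\label{prop:complex}
On functions of mean zero the following hold.
\begin{enumerate}
\item For $m\geq 1$, the operator $\cE_{k,m}$ has a left inverse $Q$ of order $-m$.
\item Given $k\geq 1$ and $w>0$, there are a module $W'$ of weight at least $w$, an equivariant differential operator $\cE':W_k\otimes C^\infty(B)\to W'\otimes C^\infty(B)$ with coefficients in $U$, and matrices $P,P'$ over $\cS$, such that
\[
\cE'\cE_k=0,\qquad P\cE_k=1,\qquad\cE_kP+P'\cE'=1 .
\]
\end{enumerate}
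\end{prop}

\begin{proof}
A finite-dimensional unitary representation of $G$ is trivial. Hence $C_0^\infty(B)$ has no nonzero finite-dimensional submodule, and neither has $W\otimes C_0^\infty(B)$ for any finite-dimensional $W$.

(1) Up to a constant, the symbol of $\cE_{k,m}$ at $\xi\neq0$ is multiplication by $\xi(Z)^m$. It is injective, since $\xi$ is a nonzero analytic function on $\cN$. So the kernel of $\cE_{k,m}$ is a finite-dimensional submodule, and it vanishes in mean zero. Take $Q=(\cE_{k,m}^*\cE_{k,m})^{-1}\cE_{k,m}^*$.

(2) \emph{Step 1: for every left $\cS$-module $\cT$ and every finite-dimensional $\fg$-module $F$, one has $\Hom_U(F,\cT)=0=\Ext^1_U(F,\cT)$.}

These groups are $H^i(\fg,F^*\otimes\cT)$ for $i=0,1$, and we may assume that $F$ is irreducible. The Lie algebra complex of $F^*\otimes C^\infty(B)$ is the de Rham complex of $B$ with coefficients in a flat bundle. Its first cohomology is $H^1(\pi_1B,F^*)$, and this vanishes. Indeed, $\pi_1B$ is a lattice in the universal cover of $G$, so it has property (T) \cite{BHV}; this settles trivial $F$. If the central subgroup $\pi_1G$ acts nontrivially on $F$, all cohomology vanishes. Otherwise, for nontrivial $F$, inflation--restriction and Borel density identify the group with $H^1(\Gamma,F^*)$. By Raghunathan's theorem \cite{Rag}, this is zero for a cocompact lattice in a simple group not locally isomorphic to $\SO(n,1)$ or $\mathrm{SU}(n,1)$.

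The summand of mean zero in this complex therefore has no cohomology in degrees $0$ and $1$. Hodge theory on $B$ gives a homotopy $h$, with entries in $\cS$, such that $dh+hd=1$ in those degrees. This identity of matrices over $\cS$ holds in every $\cS$-module.

\emph{Step 2: construction of $\cE'$.} The left ideal $I_k=UW_k^*$ has finite codimension, because it contains the $k$th powers of a basis of $\fg$. Let $J$ be the kernel of the multiplication map $U\otimes W_k^*\to I_k$. It is a finitely generated $U$-module, with a compatible, locally finite adjoint action of $G$. Let $J'\subset J$ be the $U$-submodule generated by all irreducible $G$-submodules of weight at least $w$. Since $U$ is Noetherian, $J'$ is generated by a finite-dimensional $G$-submodule $E$ of weight at least $w$.

The eigenvalues of $H$ on $J/J'$ lie in $(-w,w)$. Multiplication by $Z\in\cN$ raises the eigenvalue of a conjugate of $H$ by one. So $Z^m$ kills $J/J'$ for $m>2w$. Thus $J/J'$ is finitely generated and killed by $I_m$, hence finite-dimensional.

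Put $W'=E^*$. Applying $\Hom_U(\cdot,\cT)$ to the complex $U\otimes E\to U\otimes W_k^*\to U$ gives
\[
\cT\xrightarrow{\ \cE_k\ }W_k\otimes\cT\xrightarrow{\ \cE'\ }W'\otimes\cT ,
\]
which defines $\cE'$. This sequence is exact for every $\cS$-module $\cT$. Indeed, an element of $\ker\cE'$ is a $U$-linear map on $U\otimes W_k^*$ that kills $J'$. By Step 1 it kills $J/J'$, so it is defined on $I_k$. Since $\Ext_U^1(U/I_k,\cT)=0$, it extends to $U$.

\emph{Step 3: the homotopy.} View $\cE'$ as a $b\times a$ matrix over $\cS$, and let $\cT$ be the module of row vectors $\cS^a/\cS^b\cE'$. The classes of the standard rows form an element of $\ker\cE'\subset\cT^a$. By exactness this element is $\cE_k$ applied to the class of some row $P$. That says $1-\cE_kP=P'\cE'$ for some $P'$. Finally, $\cE_k(1-P\cE_k)=0$ and $\cE_k$ is injective, so $P\cE_k=1$.
\end{proof}

All these operators act on $\cV_0$ through the variable in $B$. They commute with operators acting in the variable in $M$, and they have finite order on the Sobolev spaces of $X$.

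\section{The linearized equation}

In this section $\theta$ is admissible and satisfies
\begin{equation}\label{eq:standing}
|\bar\theta-\theta_\rho|_q\leq1,\qquad|e|_q\leq\ep\leq1,
\end{equation}
where $q$ is as large as each statement requires. Constants may depend on $\Gamma$, $\rho$ and the parameters of the statement, but never on $\theta$ or $\ep$.

The symmetric part of $D(Z)$ on $L^2$ is a bundle endomorphism bounded in terms of $|\bar\theta|_1$. So we can fix $\lambda\geq1$ such that the group $U_t=\exp(tD(H'))$ satisfies
\[
\|U_t\|\leq e^{\lambda|t|}\quad\text{on }L^2
\]
for every $K$-conjugate $H'$ of $H$. Here $U_t$ is the tensor product of $\pi(\exp tH')$ with the pull-back by the flow of $\bar\theta(H')$.

On $W\otimes\cV$ we write $D(Z)$ for $\tau(Z)\otimes1+1\otimes D(Z)$, and we put $D_i=D(X_i)$. For $\Phi\in W\otimes\cV$ and $\omega\in\fp\otimes W\otimes\cV$ let
\[
D\Phi=(D_i\Phi)_i,\qquad D^1\omega=(D_i\omega_j-D_j\omega_i)_{i<j}.
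\]
We identify $e$ with $(e(X_i))_i$. The equivariant operators $\cE_{k,m}$ and $\cE'$ commute exactly with $D$ and $D^1$.

\subsection{Vanishing for large weights}

Let $\|\cdot\|_{(-m)}$ denote the norm of $H^{-m}(B)\otimes L^2(M)$.

\begin{lemma}\label{lem:inj}
If $m\geq0$ and $W$ has weight at least $m+\lambda+1$, then $\|\Phi\|_{(-m)}\leq C\|D\Phi\|_{(-m)}$ for all $\Phi\in W\otimes\cV$.
\end{lemma}

\begin{proof}
Let $H'$ be a $K$-conjugate of $H$. Since $\|\Ad\exp tH'\|=e^{|t|}$, the norm of $U_t$ with respect to $\|\cdot\|_{(-m)}$ is at most $Ce^{(m+\lambda)|t|}$. Let $v$ and $f$ be the components of $\Phi$ and $D(H')\Phi$ in an eigenspace of $\tau(H')$ with eigenvalue $\mu\geq m+\lambda+1$. Then
\[
v=\int_0^\infty e^{-\mu t}U_{-t}f\,dt,
\]
so $\|v\|_{(-m)}\leq C\|f\|_{(-m)}$. Finitely many such eigenspaces, for various $H'$, span $W$.
\end{proof}

\begin{lemma}\label{lem:solve}
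For each $j\geq2$ there is $w_j$ with the following property. Let $W$ have weight at least $w_j$, and let $\omega\in\fp\otimes W\otimes\cV_0$ be $K$-invariant, with $\|\omega\|_j=O(\ep)$ and $\|D^1\omega\|=O(\ep^2)$. Then there is $\Phi\in W\otimes\cV_0$ with
\[
\|\Phi\|_j=O(\ep),\qquad\|D\Phi-\omega\|=O(\ep^{3/2}).
\]
\end{lemma}

\begin{proof}
For $\zeta\in\fp\otimes W\otimes\cV$ put $\bD\zeta=(D^*\zeta,D^1\zeta)$. Write $D_i=\tau_i+u_i+s_i$, where $u_i$ and $s_i$ are the skew and symmetric parts of $D(X_i)$ on $\cV$. Accordingly $\bD=\bD_\tau+\bD_u+\bD_s$. The term $\bD_s$ is bounded independently of $W$. Moreover,
\[
\langle\bD_\tau\zeta,\bD_u\zeta\rangle=\sum_{i,i'}\big(-\langle\tau_i\zeta_i,u_{i'}\zeta_{i'}\rangle+\langle\tau_i\zeta_{i'},u_i\zeta_{i'}\rangle-\langle\tau_i\zeta_{i'},u_{i'}\zeta_i\rangle\big)=0 .
\]
Indeed, the $\tau_i$ are symmetric and commute with the skew operators $u_{i'}$, so the middle term vanishes and the other two cancel. Lemma \ref{lem:gap} now gives
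\begin{equation}\label{eq:bochner}
\|\bD\zeta\|\geq\big(c(W)^{1/2}-C\big)\|\zeta\|,
\end{equation}
with $C$ independent of $W$.

To obtain derivatives we conjugate, as in \cite{CT}. Let $\Lambda=(1+\nabla^*\nabla)^{j/2}$ on $\cV$, acting componentwise. It commutes with $\bD_\tau$ and has scalar principal symbol. So the operators $\Lambda^{\pm1}\bD\Lambda^{\mp1}-\bD$ are bounded on $L^2$, by a constant that depends on $j$ but not on $W$. By \eqref{eq:bochner}, if $w_j$ is large, the form
\[
\langle\Lambda\bD\Lambda^{-1}\zeta_1,\ \Lambda^{-1}\bD\Lambda\zeta_2\rangle
\]
is bounded and coercive for the norm $\|\bD\,\cdot\|$. By Lax--Milgram, some $\zeta_1$ in the completion makes it equal to $\langle\Lambda\omega,\zeta_2\rangle$ for all $\zeta_2$. Then $\zeta=\Lambda^{-1}\zeta_1$ satisfies
\[
\bD^*\bD\zeta=\omega,\qquad\|\bD\zeta\|_j=O(\ep).
\]
By averaging we may take $\zeta$ to be $K$-invariant, and we may subtract its mean.

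Put $\Phi=D^*\zeta$ and $\psi=D^1\zeta$, so that $\omega-D\Phi=(D^1)^*\psi$. Since $\Phi$ is $K$-invariant, $D^1D\Phi=[\Omega,\Phi]$. By \eqref{eq:flat},
\[
\|\omega-D\Phi\|^2=\langle\psi,\ D^1\omega-[\Omega,\Phi]\rangle=O(\ep^3).
\]
Finally, replace $\Phi$ by a close smooth approximation in $H^j$ of mean zero.
\end{proof}

\subsection{Descent to trivial coefficients}

\begin{prop}\label{prop:crude}
For every $j$ there is $q$ such that, under \eqref{eq:standing}, some $K$-invariant $F^0\in\cV_0$ satisfies
\[
\|F^0\|_j=O(\ep),\qquad\|DF^0-e\|_j=O(\ep^{1.4}).
\]
\end{prop}

\begin{proof}
Fix $k\geq\max(w_2,\lambda+1)$, and apply Proposition \ref{prop:complex}(2) with $w=\lambda+1$. Next choose $J$ very large compared with $j$, $k$ and the orders of $\cE',P,P'$. Then choose $m\geq1$ with $k+m\geq w_J$, and finally choose $q$.

By \eqref{eq:flat}, Lemma \ref{lem:solve} applies to $\cE_ke$ and to $\cE_{k+m}e$. It gives $\Phi$ and $\Phi'$ with
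\[
\|D\Phi-\cE_ke\|+\|D\Phi'-\cE_{k+m}e\|=O(\ep^{3/2}),\qquad\|\Phi'\|_J=O(\ep).
\]
Thus $D(\cE_{k,m}\Phi-\Phi')$ is $O(\ep^{3/2})$ in the norm $\|\cdot\|_{(-m)}$. The module $W_{k+m}$ has weight at least $m+\lambda+1$, so by Lemma \ref{lem:inj} the same bound holds for $\cE_{k,m}\Phi-\Phi'$. Apply the left inverse $Q$, and put $\tilde\Phi=Q\Phi'$. Then
\[
\|\Phi-\tilde\Phi\|=O(\ep^{3/2}),\qquad\|\tilde\Phi\|_J=O(\ep).
\]
Hence $D\tilde\Phi-\cE_ke$ is $O(\ep^{3/2})$ in $H^{-1}$ and $O(\ep)$ in $H^{J-1}$. By interpolation it is $O(\ep^{1.45})$ in $H^{J/20}$.

Since $\cE'\cE_k=0$, we have
\[
D\cE'\tilde\Phi=\cE'(D\tilde\Phi-\cE_ke).
\]
Lemma \ref{lem:inj}, with $m=0$, shows that $\cE'\tilde\Phi$ is $O(\ep^{1.45})$ in $L^2$. Interpolating again, it is $O(\ep^{1.4})$ in $H^{J/20}$.

Let $F^0=P\tilde\Phi$. Then $\|F^0\|_j=O(\ep)$ and $\cE_kF^0=\tilde\Phi-P'\cE'\tilde\Phi$. Therefore
\[
DF^0-e=P\,\cE_k(DF^0-e)=P\big(D\tilde\Phi-\cE_ke-DP'\cE'\tilde\Phi\big),
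\]
which is $O(\ep^{1.4})$ in $H^j$. Averaging $F^0$ over $K$ preserves both estimates.
\end{proof}

\subsection{Frequencies of the solution}

In Proposition \ref{prop:crude} we have no control of $q$ in terms of $j$, so a standard Nash--Moser theorem does not apply. We show instead that $F^0$ has almost the same frequency along $B$ as $e$, and that its frequency along $M$ is only polynomially larger. For $A,L\geq1$ put
\[
[f]_{s,A,L}=\max_{a+b\leq s}A^{-a}L^{-b}\sup|\nabla_B^a\nabla_M^bf| .
\]
Fix $j\geq20(\lambda+\dim X+2)$, and fix $q\geq2$ at least as large as Proposition \ref{prop:crude} requires for this $j$.

\begin{prop}\label{prop:freq}
There are constants $\kappa\geq1$ and $C_s$, $s\geq0$, with the following property. For each $\delta\in(0,1)$ there are $s(\delta)$ and $\ep(\delta)>0$ such that, if \eqref{eq:standing} holds and
\[
\ep\leq\ep(\delta),\qquad1\leq A,L\leq\ep^{-1},\qquad[\theta]_{s(\delta),A,L}\leq\ep^{-1},
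\]
then some $K$-invariant $F\in\cV_0$ satisfies
\[
|DF-e|_0\leq\ep^{1.3},\qquad|F|_2\leq C_0\ep,\qquad[F]_{s,A_+,L_+}\leq C_s\ep\ \text{ for all }s,
\]
where $A_+=A\ep^{-3\delta}$ and $L_+=LA_+^{\kappa}$.
\end{prop}

\begin{proof}
Let $E^B$ and $E^M$ be the spectral projections of the Laplacians on $B$ and on $TM$ onto the eigenvalues at most $A_+^2$ and $L_+^2$. Put $F=E^BE^MF^0$. The last two estimates follow from $\|F^0\|_j=O(\ep)$ and Sobolev embedding, with constants independent of $\delta$. In the rest of the proof constants may depend on $\delta$. It suffices to prove
\begin{equation}\label{eq:tails}
\|(1-E^B)F^0\|+\|(1-E^M)F^0\|=O(\ep^{1.35}).
\end{equation}
Indeed, interpolation with $\|F-F^0\|_j=O(\ep)$ then gives $|F-F^0|_1=O(\ep^{1.31})$, and the first estimate follows for small $\ep$.

Fix an integer $N\geq3/\delta$, and take $s=s(\delta)\geq N+1$. Put $A'=A\ep^{-\delta}$ and $L'=L\ep^{-\delta}$.

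\emph{Step 1: a formula for the high frequencies.} Choose a basis $Z_i$ of $\fg$ such that $[H_i,Z_i]=Z_i$ for some $K$-conjugates $H_i$ of $H$. Let $\Pi_i(\xi)$ be the spectral projection of the skew-adjoint operator $\pi(Z_i)$ onto the spectrum of modulus greater than $\xi$. For $v$ of mean zero, property (T) gives
\[
\|v\|\leq C\max_{i,\,|t|\leq1}\|\pi(\exp tZ_i)v-v\|\leq C\xi\|v\|+2C\max_i\|\Pi_i(\xi)v\| .
\]
So we can fix $\xi_0\in(0,1)$ such that
\begin{equation}\label{eq:poincare}
\|v\|\leq C\max_i\|\Pi_i(\xi_0)v\| .
\end{equation}

Fix $i$, and write $\Pi=\Pi_i$ and $U_t=\exp(tD(H_i))$. Then $\Pi(\xi)U_t=U_t\Pi(e^t\xi)$, and so
\[
\Pi(\xi)F^0=U_T\Pi(e^T\xi)F^0-\int_0^TU_t\Pi(e^t\xi)D(H_i)F^0\,dt .
\]
Let $\xi\geq\xi_0$, and define $T$ by $e^{\lambda T}=\ep^{-1/20}$. The first term is $O(e^{(\lambda-j)T}\ep)=O(\ep^{1.95})$. Replacing $D(H_i)F^0$ by $e(H_i)$ in the integral costs $O(\ep^{1.35})$. Moreover,
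\[
\|\Pi(A')e\|\leq C(A/A')^s\ep^{-1}=O(\ep^2),
\]
so the times with $e^t\xi\geq A'$ contribute $O(\ep^{1.95})$. Taking $\xi=A'$ and then $\xi=\xi_0$, we obtain, in $L^2$,
\begin{align}
\Pi(A')F^0&=O(\ep^{1.35}),\label{eq:high}\\
\Pi(\xi_0)F^0&=-\int_0^{T'}U_t\Pi(e^t\xi_0)e(H_i)\,dt+O(\ep^{1.35}),\label{eq:low}
\end{align}
where $T'=\min(T,\log(A'/\xi_0))$.

\emph{Step 2: frequency along $B$.} Let $\phi\in C_c^\infty(\BR)$ have integral one and vanishing moments of orders $1,\dots,N$. Put $A''=A'\ep^{-\delta}$ and
\[
S_i=\int\phi(t)\,\pi(\exp(tZ_i/A''))\,dt .
\]
The spectral theorem and \eqref{eq:high} give
\[
\|(1-S_i)F^0\|\leq C(A'/A'')^N\|F^0\|+C\|\Pi_i(A')F^0\|=O(\ep^{1.35}).
\]
So the product $S$ of the $S_i$ satisfies $\|(1-S)F^0\|=O(\ep^{1.35})$. Since the $Z_i$ form a basis, $S$ is convolution with a smooth kernel at scale $1/A''$. Thus $SF^0$ has norm $O((A'')^N)$ in $H^N(B)\otimes L^2(M)$. Hence $\|(1-E^B)SF^0\|=O((A''/A_+)^N)=O(\ep^3)$, which bounds the first term of \eqref{eq:tails}.

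\emph{Step 3: frequency along $M$.} The derivatives along $M$ of order at most $s$ of $\bar\theta$ and $e$ are $O(\ep^{-1}L^s)=O((L')^{s-1})$. Interpolating with \eqref{eq:standing} gives
\[
|\bar\theta|_{b+1}=O((L')^b),\qquad\|\nabla_M^be\|=O((L')^b)\qquad(0\leq b\leq N).
\]
Let $v(t)=U_tv$. Commuting $\nabla_M^b$ with the Lie derivative along $\bar\theta(H_i)$ yields
\[
\frac{d}{dt}\|\nabla_M^bv(t)\|\leq\kappa_0(b+1)\|\nabla_M^bv(t)\|+C\sum_{b'<b}(L')^{b-b'}\|\nabla_M^{b'}v(t)\| .
\]
Here $\kappa_0\geq1$ depends only on $M$ and the bound for $|\bar\theta|_1$. The projections $\Pi$ commute with $\nabla_M$. By Gronwall's inequality and induction on $b$, the integrand in \eqref{eq:low} therefore has norm $O((L')^Ne^{\kappa_0(N+1)t})$ in $L^2(B)\otimes H^N(M)$.

Put $\kappa=2\kappa_0$. The integral then has norm $O\big((L'(A')^\kappa)^N\big)$ in that space. Since $L_+\geq L'(A')^\kappa\ep^{-\delta}$, its image under $1-E^M$ is $O(\ep^3)$ in $L^2$. Thus
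\[
\|\Pi_i(\xi_0)(1-E^M)F^0\|=O(\ep^{1.35})\quad\text{for all }i .
\]
Now \eqref{eq:poincare} bounds the second term of \eqref{eq:tails}.
\end{proof}

\section{Extension of perturbed actions}

\subsection{One step of the iteration}

Fix $\eta=1/(500\kappa q)$.

\begin{prop}\label{prop:step}
In Proposition \ref{prop:freq}, suppose also that $\delta\leq\eta$ and $A,L\leq\ep^{-\eta}$. Let $h$ be the time-one map of $-F$, and define $\theta_+$ by $h_*(Z+\theta(Z))=Z+\theta_+(Z)$. After increasing $s(\delta)$ and $C_s$ and decreasing $\ep(\delta)$, the map $\theta_+$ is admissible and
\[
|\theta_+-\bar\theta|_q\leq\tfrac12\ep^{5/4},\qquad[\theta_+]_{s,A_+,L_+}\leq C_s\big(1+[\theta]_{s,A,L}\big)\ \text{ for all }s .
\]
The constants $C_s$ remain independent of $\delta$.
\end{prop}

\begin{proof}
Admissibility holds because $F$ is vertical and $K$-invariant. The choice of $\eta$ gives $A_+,L_+\leq\ep^{-1/(100q)}$.

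Rescale local coordinates on $B$ by $A_+$ and on $M$ by $L_+$. In these coordinates the derivatives of $F$ of order $s$ are $O(C_sL_+\ep)$. So $h$ and $h^{-1}$ have derivatives of each positive order bounded by constants depending only on that order. In the original coordinates,
\[
\theta_+(Z)=\big(\partial_xh\cdot Z+\partial_mh\cdot\theta(Z)\big)\circ h^{-1},
\]
where we take the $M$-component of $h$. The factor $\partial_mh$ is bounded in each norm $[\,\cdot\,]_{s,A_+,L_+}$, and $\partial_xh$ is $O(A_+\ep)$ in each of them. The second estimate follows.

Taylor's formula gives, in $C^0$,
\[
\theta_+(Z)=\theta(Z)-[Z+\theta(Z),F]+O(\ep^2)=\bar\theta(Z)+e(Z)-D(Z)F+O(\ep^2).
\]
Hence $|\theta_+-\bar\theta|_0=O(\ep^{1.3})$. For $s=s(\delta)$, the second estimate gives $|\theta_+-\bar\theta|_s=O(\ep^{-1-s/(100q)})$. If $s\geq100q$, interpolation yields $|\theta_+-\bar\theta|_q=O(\ep^{1.26})$. This proves the first estimate for small $\ep$.
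\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $q\geq l+2$. Put $\delta_0=\eta/(100\kappa)$ and $r=s(\delta_0)+1$. Lemma \ref{lem:susp} gives a smooth admissible $\theta_0$ with $|\theta_0-\theta_\rho|_{s(\delta_0)}\leq\ep_0/2$, where $\ep_0$ is as small as we please. Let
\[
\ep_n=\ep_0^{(5/4)^n},\qquad A_0=L_0=1 .
\]
We apply Proposition \ref{prop:step} repeatedly, with parameters $\delta_n\leq\delta_0$ to be chosen. This produces $\theta_n$, $F_n$, $h_n$, $A_n$ and $L_n$. We check the hypotheses by induction.

The first estimate of Proposition \ref{prop:step} gives $|\theta_{n+1}-\bar\theta_{n+1}|_q\leq\ep_{n+1}$ and $|\bar\theta_{n+1}-\bar\theta_n|_q\leq\ep_{n+1}$. So \eqref{eq:standing} persists.

Write $A_n=\ep_n^{-a_n}$ and $L_n=\ep_n^{-b_n}$. Then
\begin{equation}\label{eq:rec}
a_{n+1}=\tfrac45(a_n+3\delta_n),\qquad b_{n+1}=\tfrac45b_n+\kappa a_{n+1}.
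\end{equation}
Hence $a_n\leq12\delta_0\leq\eta$ and $b_n\leq60\kappa\delta_0\leq\eta$.

Finally, whatever the choice of the $\delta_n$, the second estimate gives
\begin{equation}\label{eq:growth}
1+[\theta_n]_{s,A_n,L_n}\leq(1+C_s)^n\big(1+[\theta_0]_{s,1,1}\big)\quad\text{for all }s .
\end{equation}
The right side of \eqref{eq:growth} grows exponentially in $n$, while $\ep_n^{-1}$ grows doubly exponentially. Consider the two remaining hypotheses,
\[
\ep_n\leq\ep(\delta),\qquad[\theta_n]_{s(\delta),A_n,L_n}\leq\ep_n^{-1}.
\]
If $\ep_0$ is small, they hold for $\delta=\delta_0$ and all $n$. For any other $\delta$ they hold for all $n$ beyond an index that depends only on $\delta$ and $\theta_0$. So the iteration can be continued indefinitely, with $\delta_n\to0$.

By \eqref{eq:rec}, $a_n$ and $b_n$ then tend to zero. For every $s$ it follows that
\[
|F_n|_s\leq C_s\ep_n\max(A_n\ep_n^{-3\delta_n},L_{n+1})^s=\ep_n^{1-o(1)} .
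\]
The compositions $h_n\circ\dots\circ h_0$ therefore converge in $C^\infty$ to a diffeomorphism $h$ preserving each fiber of $X\to B$. It carries $\theta_0$ to $\theta'=\lim\theta_n$. This limit is independent of $x\in B$, because $\theta_n-\bar\theta_n\to0$. By Lemma \ref{lem:susp}, $\alpha$ extends to a smooth action $\sigma$ of $G$.

For all $n$ we have $|F_n|_q=O(\ep_n^{0.99})$. So, as $\ep_0\to0$, the diffeomorphism $h$ tends to the identity and $\theta'$ tends to $\theta_\rho$, both in $C^q$. The formula at the end of the proof of Lemma \ref{lem:susp} then shows that $\sigma\to\rho$ in $C^l$.
\end{proof}

Corollary \ref{cor:rigid} follows by restricting to $\Gamma$ a conjugacy between $\sigma$ and $\rho$.

\section{Construction of exotic actions}

In this section $G=\SL(3,\BR)$, and we prove Theorem \ref{thm:exotic}. We deform an algebraic action over an open orbit whose stabilizer is one-dimensional, where cocycles are abundant. Put $h_u=\diag(1,e^u,e^{-u})$.

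\subsection{The lattice}

Let $\Gamma_0$ be the special unitary group of the form $\diag(1,1,-\sqrt2)$ over $\BZ[2^{1/4}]$, relative to the extension $\BQ(2^{1/4})/\BQ(\sqrt2)$. At the other real place of $\BQ(\sqrt2)$ the group is $\mathrm{SU}(3)$, so $\Gamma_0$ is a cocompact lattice in $G$. It contains a lattice of $\SO(2,1)$, and hence an element $\gamma_0$ conjugate to some $h_u$ with $u>0$.

The group $\Gamma_0$ is residually finite and not virtually abelian. So it has a finite quotient with no abelian subgroup of index at most two. Let $\Gamma$ be the kernel, and let $\gamma_1\in\Gamma$ be a positive power of $\gamma_0$, conjugate to $h_\ell$. The centralizer of $\gamma_1$ is abelian, so its $\Gamma_0$-conjugacy class splits into at least three $\Gamma$-classes. Choose $\gamma_2$ in this class that is not $\Gamma$-conjugate to $\gamma_1^{\pm1}$. The sets
\[
C_i=\{\Gamma g:\ g^{-1}\gamma_ig=h_{\pm\ell}\}\subset B,\qquad i=1,2,
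\]
are compact and disjoint. Choose $f\in C^\infty(B)$ equal to $0$ on $C_1$ and to $1$ on $C_2$.

\subsection{The actions}

Write points of $M_0={\bf S}^3\times{\bf S}^2\times{\bf S}^2$ as $z=((v_1,w),v_2,v_3)$, with $v_i\in\BR^3$ and $w\in\BR$. The group $G$ acts linearly on each $v_i$, followed by normalization in each factor. The function $\Delta(z)=w\det(v_1,v_2,v_3)$ satisfies
\[
\Delta(gz)=J(g,z)\Delta(z),\qquad J(g,z)^{-1}=|(gv_1,w)|^2\,|gv_2|\,|gv_3| .
\]
On the invariant open set $O=\{w>0,\ \Delta>0\}$, let $s(z)\in G$ be the matrix with columns $v_1/w$, $v_2$ and $wv_3/\det(v_1,v_2,v_3)$. Then
\[
g\,s(z)=s(gz)\,h_{u(g,z)},\qquad u(g,z)=\log|gv_2| .
\]
It follows that
\[
c(\gamma,z)=\int_0^{u(\gamma,z)}f\big(\Gamma s(\gamma z)h_u\big)\,du
\]
is an additive cocycle for the action of $\Gamma$ on $O$. Put $c=0$ outside $O$.

The matrices $s$ and $s^{-1}$, and each of their derivatives, are bounded by powers of $1/\Delta$. All left-invariant derivatives of $f$ are bounded. So there is $N$ such that, for each $\gamma$, the derivatives of $c(\gamma,\cdot)$ of order at most $r$ are $O(\Delta^{-N})$ on $O$. Since $\Delta$ vanishes on $\partial O$, the function $\Delta(\gamma z)^mc(\gamma,z)$ is $C^r$ on $M_0$ for $m>N+r$. On $M=M_0\times(\BR\cup\{\infty\})$ define
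\begin{align*}
\rho(g)(z,y)&=\big(gz,\ J(g,z)^my\big),\\
\alpha_t(\gamma)(z,y)&=\big(\gamma z,\ J(\gamma,z)^my+t\,\Delta(\gamma z)^mc(\gamma,z)\big).
\end{align*}
Over $O$, in the coordinate $y/\Delta^m$, the map $\alpha_t(\gamma)$ translates the fibers by $tc(\gamma,z)$. So $\alpha_t$ is a path of $C^r$ actions with $\alpha_0=\rho|_\Gamma$.

\begin{proof}[Proof of Theorem \ref{thm:exotic}]
Let $t\neq0$. If $\alpha_t$ extended to $G$, then $\alpha_t(\gamma_1)$ and $\alpha_t(\gamma_2)$ would be topologically conjugate. We compare their fixed sets.

The fixed set of $\gamma_i$ in $M_0$ is a finite union of disjoint circles and points, and $J(\gamma_i,\cdot)$ is constant on each of them. If $z\in O$ is fixed by $\gamma_i$, then $u(\gamma_i,z)=\pm\ell$ and $\Gamma s(z)h_u\in C_i$ for all $u$. Thus $c(\gamma_1,z)=0$ at the fixed points of $\gamma_1$, and $c(\gamma_2,z)=\pm\ell$ at the fixed points of $\gamma_2$ in $O$.

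So $\alpha_t(\gamma_1)$ has the same fixed set as $\rho(\gamma_1)$, and each component of this set is a manifold.

On the other hand, one of the circles fixed by $\gamma_2$ meets $O$ in an open arc $I$, and $J(\gamma_2,\cdot)=1$ on that circle. Over $I$, the map $\alpha_t(\gamma_2)$ fixes only $I\times\{\infty\}$. Over an endpoint of $I$ it fixes the whole fiber. One component of its fixed set is therefore locally an arc at some points, and also contains a tripod. That component is not a manifold.
\end{proof}

\end{document}
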